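# Polynomial equidistribution of unipotent flows on semisimple arithmetic quotients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a unipotent orbit segment in a semisimple arithmetic quotient equidistributes with a polynomial error, unless a proper rational subgroup obstructs it at a polynomial scale. There is no restriction on the rank, the unipotent element, its centralizer or the intermediate subgroups. The same holds for polynomial trajectories and for translates of analytic submanifolds. We deduce effective multiple equidistribution in the whole of Shi's expanding cone, and an effective form of Shah's theorem on nondegenerate manifolds in every dimension.

## 1. Results

Let $\mathbf G$ be a connected semisimple $\mathbb Q$-group, $G=\mathbf G(\mathbb R)^\circ$, and $\Gamma\subset G\cap\mathbf G(\mathbb Q)$ an arithmetic lattice. Assume that $G$ has no compact factors or that $\Gamma$ is a congruence subgroup. Let $\mu$ be the invariant probability measure on $X=G/\Gamma$. A right invariant Riemannian metric on $G$ defines a metric on $X$. We write $\|f\|_{\rm Lip}$ for the sup norm plus the Lipschitz constant.

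Fix a Euclidean norm on $\mathfrak g=\operatorname{Lie}G$ and a $\Gamma$-stable rational lattice $\mathfrak g_{\mathbb Z}$ closed under brackets. For a connected $\mathbb Q$-subgroup $\mathbf L$, let $w_{\mathbf L}$ generate $\bigwedge^{\dim\mathbf L}(\operatorname{Lie}\mathbf L\cap\mathfrak g_{\mathbb Z})$.

Let $\mathcal F$ be a finite-dimensional space of real analytic functions on a connected neighbourhood of $I=[0,1]^k$. An *$\mathcal F$-map* is a continuous map $\phi:I\to G$ such that the entries of $\operatorname{Ad}\phi$ lie in $\mathcal F$. This class is stable under left and right translation. Put
$$\mathcal D(\phi)=\min_{\mathbf L}\ \sup_{s\in I}\|\phi(s)w_{\mathbf L}\|,$$
where $\mathbf L$ runs over the connected $\mathbb Q$-subgroups that are not normal.

**Theorem A.** *There are $C,\kappa>0$, depending only on $X$ and $\mathcal F$, such that every $\mathcal F$-map $\phi$ and all bounded Lipschitz functions $f$ on $X$ and $\psi$ on $I$ satisfy*
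$$\Big|\int_I f(\phi(s)\Gamma)\psi(s)\,ds-\mu(f)\int_I\psi\Big|\le C\|f\|_{\rm Lip}\|\psi\|_{\rm Lip}\,\mathcal D(\phi)^{-\kappa}.$$

Taking for $\mathcal F$ the polynomials of degree at most $\dim G$ gives a polynomial form of Ratner's equidistribution theorem [Ra].

**Corollary B.** *There are $C,\kappa>0$, depending only on $X$, with the following property. For every one-parameter unipotent subgroup $(u_r)$, every $g\in G$ and all $T,B\ge1$, at least one of the following holds.*

1. *$\big|\frac1T\int_0^Tf(u_rg\Gamma)\,dr-\mu(f)\big|\le C\|f\|_{\rm Lip}B^{-\kappa}$ for all $f$.*
2. *Some connected non-normal $\mathbb Q$-subgroup $\mathbf L$ satisfies $\sup_{0\le r\le T}\|u_rgw_{\mathbf L}\|\le B$.*

The second alternative is the usual linearized obstruction [DM]. It says that $g^{-1}u_rg$ nearly lies in the stabilizer of $w_{\mathbf L}$, a proper $\mathbb Q$-subgroup.

Our starting point was Shi's paper [Shi]. Let $H$ be a connected normal subgroup of $G$, without compact factors, whose Lie algebra lies in no proper rational ideal. Let $U_H$ be the unipotent radical of a parabolic subgroup of $H$ that is proper in every simple factor. Let $A$ be a maximal split torus of this parabolic, and $A^+=\exp\mathfrak a^+$ its expanding cone. For $a\in A^+$ put $\langle a\rangle=\operatorname{dist}(\log a,\partial\mathfrak a^+)$.

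Shi's Theorem 1.5 gives a rate only on the subcone where a fixed horospherical subgroup is expanded. After his Theorem 1.6 he leaves open multiple equidistribution with a rate on the whole cone, even for periodic orbits. We settle this for arithmetic lattices.

**Corollary C.** *For each $q\ge1$ there is $\kappa>0$ such that, for Lipschitz $\psi\in C_c(U_H)$, all $x_j$ in a compact set $\Omega\subset X$ and all $a_j\in A^+$,*
$$\int_{U_H}\psi(u)\prod_{j=1}^qf_j(a_j\cdots a_1ux_j)\,du=\int\psi\cdot\prod_j\mu(f_j)+O_{q,\psi,\Omega}\Big(e^{-\kappa\min_j\langle a_j\rangle}\prod_j\|f_j\|_{\rm Lip}\Big).$$

Next let $X=\mathrm{SL}_{n+1}(\mathbb R)/\mathrm{SL}_{n+1}(\mathbb Z)$. Put $u(\xi)=\left(\begin{smallmatrix}1&\xi\\0&1_n\end{smallmatrix}\right)$ and $a_{\mathbf t}=\operatorname{diag}(e^{t_1+\dots+t_n},e^{-t_1},\dots,e^{-t_n})$ with all $t_i>0$. The following makes Shah's theorem [Sh2] effective.

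**Corollary D.** *Let $\varphi:I\to\mathbb R^n$ be analytic, with image in no affine hyperplane. There is $\kappa>0$ such that, uniformly for $x$ in compact sets,*
$$\int_If\big(a_{\mathbf t}u(\varphi(s))x\big)\,ds=\mu(f)+O\big(\|f\|_{\rm Lip}\,e^{-\kappa\min_it_i}\big).$$

### Previous results

Polynomial rates were known for horospherical groups [KM2, Shi], nilmanifolds [GT], closed semisimple orbits [EMV], certain orbits in spaces of affine lattices [St, Kim], Diophantine lines in $\mathrm{SL}_3$ [CY], and Zariski dense random walks [BH]. For non-horospherical unipotent groups in semisimple quotients, the strongest results I know are these.

- Lindenstrauss–Mohammadi–Wang [LMW] treat $\mathrm{SL}_2(\mathbb C)$ and $\mathrm{SL}_2(\mathbb R)^2$.
- Yang [Ya] treats the singular flow in $\mathrm{SL}_3(\mathbb R)$. Lindenstrauss–Mohammadi–Wang–Yang [LMWY] treat regular flows in quasi-split groups of absolute rank two. Xing [Xi] treats polynomial trajectories in $\mathrm{SL}_3(\mathbb R)$.
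- Lin [Lin] treats horospherical subgroups of a semisimple $H<G$ when $\mathfrak g/\mathfrak h$ is irreducible and a further nondegeneracy condition holds.
- Lindenstrauss–Mohammadi–Yang [LMY] sketch a proof for forms of $\mathrm{SL}_2^n$.

In particular, to my knowledge Corollary B is new for every one-parameter unipotent flow on $\mathrm{SL}_n(\mathbb R)/\mathrm{SL}_n(\mathbb Z)$ with $n\ge4$.

The proof is by contradiction, and I do not compute $C$ or $\kappa$. The theorem also does not describe the distribution inside a proper orbit when an obstruction occurs.

### Method

A badly distributed orbit yields a set of less than full dimension at some polynomial scale. We show that such a set contains large parts of orbits of bigger and bigger unipotent groups, until mixing gives a contradiction. The main new device replaces the ergodic theorem. If the set has *minimal dimension* in a suitable class, then each long orbit piece in it visits a large part of the set. Minimality costs only a bounded power of the scale, so the rate is polynomial.

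Several ideas are adapted from earlier work: minimal sets [Ma], the comparison of forward and backward entropy [MT], exponential drift [BQ], preservation of dimension by submodularity [BH], closing lemmas [EMV, LMMSW], unipotent approximation of trajectories [Sh1], and the passage from high dimension to equidistribution [Ve, LMW]. We use neither Ratner's theorems nor any sum-product or projection theorem.

## 2. Preliminaries

### Sequences

Every object depends on a suppressed index $\iota\in\mathbb N$ unless it is called *fixed*. The data $\mathbf G,\Gamma,\mathcal F$ are fixed, and there is a parameter $R=R_\iota\to\infty$. Limits are taken along a fixed nonprincipal ultrafilter, and assertions are meant for a set of $\iota$ in that ultrafilter. Estimates for a family are uniform over the family. It suffices to check them along every sequence of members. Sets are Borel.

We write $A\lesssim B$ for $A=O(B)$, and $A\lessapprox B$ for $A\le R^{o(1)}B$. A nonnegative quantity is:

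- *moderate* if it is at most $R^K$ for some fixed $K$, and *huge* otherwise;
- *negligible* if it is at most $R^{-K}$ for every fixed $K$.

A subset of a set of finite measure is *substantial* if its relative measure is $\gtrapprox1$. The positive constants $C,c$ do not depend on auxiliary fixed parameters such as $K,t,\varepsilon$.

We often *diagonalize*. Suppose countably many conditions are given, and for each fixed $j$ an object $O^{(j)}$ satisfies the first $j$ of them. Then $O^{(j(\iota))}$ satisfies all of them if $j(\iota)\to\infty$ slowly enough. Note that $A\lessapprox B$ is the countable family of conditions $A\le R^{1/i}B$.

### Standard facts

After passing to a finite cover and lifting $\phi$, we may assume that $G=\prod G_i$ and $\Gamma=\prod\Gamma_i$, with $\mathbf G_i$ simply connected and almost $\mathbb Q$-simple. This does not change $\mathcal D$. Write $\mathfrak g=\bigoplus\mathfrak g_i$ and $\|g\|=\|\operatorname{Ad}g\|$. A *representation* $W$ is a fixed $\mathbb Q$-representation of the adjoint group, with a Euclidean norm and a $\Gamma$-stable rational lattice $W_{\mathbb Z}$. We enlarge $\mathcal F$ by products and derivatives as needed.

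**(F1) Remez inequality** ([KM1, §3]). If $F$ has coordinates in $\mathcal F$ and $S\subset I$, then $\sup_I\|F\|\lesssim|S|^{-C}\sup_S\|F\|$. Also $\sup\|\partial_jF\|\lesssim\sup\|F\|$. Both apply to polynomials of bounded degree on rescaled boxes.

**(F2) Quantitative nondivergence** ([KM1], [Kl, Theorem 2.2]). Let $L(s):\mathbb R^N\to\mathbb R^{N'}$ be injective, with entries in $\mathcal F$. For a nonzero primitive $\Delta\subset\mathbb Z^N$, let $w_\Delta$ be the wedge of a basis. Suppose $\sup_s\|L(s)w_\Delta\|\ge\rho^{\operatorname{rk}\Delta}$ for all $\Delta$. Then, outside a set of $s$ of measure $\lesssim\eta^c$, we have $\|L(s)w\|\ge\eta\rho$ for all $w\in\mathbb Z^N\setminus0$. (Apply the cited theorem to $\rho^{-1}(L^*L)^{1/2}$ on finitely many small balls.)

**(F3) Mixing** ([KS], [Cl]; see [EMV, §6]). For some fixed $l$, and all $g=(g_i)\in G$,
$$\Big|\int f_1(gx)f_2(x)\,d\mu-\mu(f_1)\mu(f_2)\Big|\lesssim\big(\min_i\|g_i\|\big)^{-c}\|f_1\|_{C^l}\|f_2\|_{C^l}.$$
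This is the only use of the assumption on compact factors or congruence.

**(F4) Reduction theory.** The *height* of $x\in X$ is the least $\|g\|$ with $x=g\Gamma$. It is polynomially bounded in terms of the inverse length of the shortest nonzero vector of $g\mathfrak g_{\mathbb Z}$. The inverse injectivity radius is polynomially bounded in terms of the height.

We also use the Łojasiewicz inequality on compact semialgebraic sets.

### Diophantine maps

Call an $\mathcal F$-map $\phi$ *Diophantine* if, for each representation $W$, the quantity $\sup_s\|\phi(s)w\|$ is huge, uniformly over the $w\in W_{\mathbb Z}$ that are not $G$-invariant.

**Lemma 2.1.** *If $\mathcal D(\phi)$ is huge, then $\phi$ is Diophantine.*

*Proof.* Let $\Delta\subset\mathfrak g_{\mathbb Z}$ minimize $\rho=\sup_s\|\phi(s)w_\Delta\|^{1/\operatorname{rk}\Delta}$. By (F2), for $s$ in a set $I_0$ of measure at least $1/2$, all nonzero vectors of $\phi(s)\mathfrak g_{\mathbb Z}$ have length $\gtrsim\rho$. By Minkowski's second theorem, $\phi(s)\Delta$ is then spanned over $\mathbb Q$ by vectors of length $\lesssim\rho$.

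Suppose $\rho=o(1)$. Every product of the operators $\operatorname{ad}$ of these vectors has integral trace of size less than $1$, hence trace $0$. So $\Delta$ generates the Lie algebra of a nontrivial unipotent $\mathbb Q$-subgroup $\mathbf L$. Taking brackets of the short vectors gives $\|\phi(s)w_{\mathbf L}\|\le1$ on $I_0$. By (F1) this contradicts the hypothesis. Hence $\rho\gtrsim1$, and for $s\in I_0$ there is $\gamma_s\in\Gamma$ with $\|\phi(s)\gamma_s\|\lesssim1$.

Now suppose $w\in W_{\mathbb Z}$ is not invariant and $\sup\|\phi(s)w\|$ is moderate. The integral vectors $\gamma_s^{-1}w$ are moderate. Let $\mathbf L$ be the connected stabilizer of $w$. The Lie algebra of $\gamma_s^{-1}\mathbf L\gamma_s$ is the kernel of a moderate integral matrix. So $\|\phi(s)w_{\mathbf L}\|$ is moderate on $I_0$, and hence on $I$. Therefore $\mathbf L$ is normal.

Thus $\mathbf L$ acts trivially on some $\mathfrak g_i$. The stabilizer of $w$ in $\Gamma$ acts on $\mathfrak g_i\cap\mathfrak g_{\mathbb Z}$ through a finite group, necessarily of bounded order. On a subset of $I_0$ of non-negligible measure, $\gamma_s^{-1}w$ is constant. On a further such subset, $\gamma_s$ acts on $\mathfrak g_i$ as a single element $\gamma$. Let $\mathbf T$ be a fixed maximal $\mathbb Q$-torus of $\mathbf G_i$. Then $\phi(s)w_{\gamma\mathbf T\gamma^{-1}}$ is bounded on this subset, hence moderate on $I$. This is a contradiction. ∎

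**Lemma 2.2.** *Let $\phi$ be Diophantine and $B\ge1$ moderate. Let $Y=(Y_i):I\to\mathfrak g$ have coordinates in $\mathcal F$, with $\sup\|Y_i\|\gtrsim B$ for every $i$. Let $W$ have no nonzero invariant vectors. Outside a set of $s$ of measure $\lesssim\eta^c$,*
$$\|\phi(s)w\|+\|Y(s)\phi(s)w\|\ge\eta B^{1/\dim W}\qquad(w\in W_{\mathbb Z}\setminus0).$$

*Proof.* Apply (F2) to $L(s)w=(\phi(s)w,Y(s)\phi(s)w)$. If $w_\Delta$ is not invariant, then $\sup\|Lw_\Delta\|\ge\sup\|\phi w_\Delta\|$ is huge. Otherwise $\Delta$ spans a rational subrepresentation $W'$, on which some $\mathfrak g_i$ acts faithfully. In that case
$$\|L(s)w_\Delta\|\ge\|w_\Delta\|\,\|Y(s)|_{W'}\|\gtrsim\|Y_i(s)\|.$$
The last bound is uniform in $W'$: the trace form of $W'$ is nondegenerate on $\mathfrak g_i$, and only finitely many trace forms occur. ∎

## 3. Thick sets

In §§3–7 we fix a nilpotent $\mathsf e\in\mathfrak g$ with a nonzero component in every $\mathfrak g_i$. Complete it to an $\mathfrak{sl}_2$-triple with semisimple element $\mathsf h$, and put
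$$u_r=\exp(r\mathsf e),\qquad U=\{u_r\},\qquad a_t=\exp\big(t(\log R)\mathsf h\big).$$
Then $a_t$ acts on the weight space $\mathfrak g^\lambda$ by $R^{\lambda t}$. The weights are integers, and we let $m$ be the largest. We may take the weight spaces to be orthogonal.

Let $G^+$ and $P^-$ be the connected groups with Lie algebras $\mathfrak g^{>0}$ and $\mathfrak g^{\le0}$. Define $\pi(pn)=n$ for $p\in P^-$ and $n\in G^+$. By [HS], $G^+$ has a symmetric subadditive homogeneous norm, so that
$$|a_tna_{-t}|_+=R^t|n|_+,\qquad|\exp w|_+\asymp\max_\lambda\|w_\lambda\|^{1/\lambda}.$$
Put $d_+(n,n')=|nn'^{-1}|_+$.

A subgroup $V=\exp\mathfrak v\subset G^+$ is *admissible* if $\mathfrak v$ is graded and contains $\mathsf e$. It may depend on $\iota$. Put
$$V(\rho)=\{v\in V:|v|_+\le\rho\},\qquad Q=\sum_\lambda\lambda\dim\mathfrak v^\lambda.$$
Lebesgue measure on $\mathfrak v$ is a Haar measure on $V$, and $|V(\rho)|\asymp\rho^Q$.

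Let $\mathfrak v^\perp$ be the orthogonal complement of $\mathfrak v$ in $\mathfrak g^{>0}$. Solving weight by weight, each $n\in G^+$ is uniquely $\exp(\xi)v$ with $\xi\in\mathfrak v^\perp$ and $v\in V$. These coordinates are polynomial, with bounded degree and coefficients, and they commute with dilations. Consequently $d_+(n,V)\asymp|\exp\xi|_+$.

The *$\delta$-cells* of $X$ are the Voronoi cells of a maximal $\delta$-separated set. For fixed $\sigma>0$ put
$$\alpha_\sigma(Z)=\lim\log_R\#\{R^{-\sigma}\text{-cells meeting }Z\}.$$

**Definition.** A set $Z\subset X$ is *generic* if, for each representation $W$ without nonzero invariant vectors and all fixed $t\in\mathbb R$ and $b\ge0$,
$$\|gw\|+R^b\|\mathsf e\,gw\|\gtrapprox R^{b/\dim W}\qquad(g\Gamma\in a_tZ,\ w\in W_{\mathbb Z}\setminus0).\tag{1}$$
A nonempty set $Z$ is *$V$-thick* if $\{v\in V(\rho):vz\in Z\}$ is substantial in $V(\rho)$, uniformly in $z\in Z$, whenever $\rho$ and $\rho^{-1}$ are moderate.

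If $Z$ is generic, then (1) with $b=0$ and (F4) show that every $a_tZ$ has height $\lessapprox1$. In particular $\alpha_\sigma(a_tZ)\le\sigma\dim G$.

The core of the paper is the following statement, proved in §7.

**Theorem 3.1.** *If $Z$ is generic and $U$-thick, then $\alpha_1(Z)=\dim G$.*

Fix $\beta<\dim G$. Call $Z$ *bad* if it is generic and $\alpha_1(a_tZ)\le\beta$ for every fixed $t\in\mathbb R$. Genericity and badness are countable families of conditions, since rational $t$ and $b$ suffice. They pass to subsets, to translates by $a_t$ with $t$ fixed, to negligible neighbourhoods, and to diagonal sequences. Thickness passes to such translates and to diagonal sequences.

**Lemma 3.2.** *Suppose $L\to\infty$, and $vx\in Z$ for all $v$ in a substantial set $S\subset V(R^L)$. Then $Z$ contains a $V$-thick set.*

*Proof.* Let $\eta$ be the relative measure of $S$, and $J=\min(L,\log R)$. For each dyadic $\rho\in[R^{-J},R^J]$, cover $V(R^L)$ by $\lesssim(R^L/\rho)^Q$ balls of radius $\rho/2$. Whenever one of these balls meets the current set in a nonempty set of measure less than $\eta\rho^Q/(\log R)^3$, delete that intersection. Each ball is used at most once, so the total loss is $o(|S|)$. If $S'$ is what remains, $S'x$ is thick. ∎

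**Lemma 3.3.** *Let $g$ be $o(1)$-close to $1$, and let $n$ range over a bounded subset of $G^+$.*

1. *The map $n\mapsto\pi(ng)$ is bi-Lipschitz for $d_+$, with inverse $n\mapsto\pi(ng^{-1})$.*
2. *If $K\ge0$ and $a_Kba_{-K}$ is $o(1)$-close to $1$, then $d_+(\pi(bng),\pi(ng))\le R^{-K}$.*

*Proof.* Write $ng=p\,\pi(ng)$. For all $t\ge0$ the element $a_tpa_{-t}$ is $o(1)$-close to $1$. We have $\pi(bng)=\pi(bp)\pi(ng)$, and $\pi$ commutes with conjugation by $a_t$. This gives (2). For (1), take $b\in G^+$ with $|b|_+=R^{-t}\le1$. Conjugating by $a_t$ gives $|\pi(bp)|_+\le2|b|_+$. The same applies to $g^{-1}$. ∎

**Lemma 3.4 (overlap).** *Let $i$ range over a probability space. Let the $g_i$ be $o(1)$-close to $1$, and let $S_i\subset V(1)$ be substantial. Suppose $\bigcup_i\pi(S_ig_i)$ is covered by $A\rho^{-Q}$ balls of $d_+$-radius $\rho\le1$. Then there is $i'$ such that, for a set of $i$ of probability $\gtrapprox1/A$,*
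$$\big|\{v\in S_i:\ d_+(\pi(vg_ig_{i'}^{-1}),S_{i'})\le C\rho\}\big|\gtrapprox1/A.$$

*Proof.* Make the balls into disjoint sets $D$, and put $m_i(D)=|\{v\in S_i:\pi(vg_i)\in D\}|$. By Lemma 3.3, $m_i(D)\lesssim\rho^Q$. By Cauchy–Schwarz,
$$\mathbb E_{i,i'}\sum_{D:\,m_{i'}(D)>0}m_i(D)\gtrsim\rho^{-Q}\sum_D\big(\mathbb E_im_i(D)\big)^2\gtrapprox1/A.$$
The inner sum on the left is $O(1)$. Choose $i'$ by averaging, and apply the map $n\mapsto\pi(ng_{i'}^{-1})$. ∎

## 4. Controlling the dimension at all times

**Proposition 4.1.** *Let $Z$ be generic and $V$-thick, and fix $\sigma>0$. There is a generic $V$-thick set $Z^*$ with $\alpha_\sigma(a_tZ^*)\le\alpha_\sigma(Z)$ for every fixed $t\in\mathbb R$. If $Z$ is bad, so is $Z^*$.*

*Proof.* Entropy $\mathrm H$ and mutual information $\mathrm I$ are taken in base $R$. For a random point $y$, let $\mathrm H_\sigma(y)$ be the entropy of its $R^{-\sigma}$-cell. Fix $\varepsilon>0$ and a large integer $M$, and put
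$$s=\varepsilon/M,\qquad\bar{\mathrm H}(y)=\frac1M\sum_{j=1}^M\mathrm H_{\sigma+js}(y).$$
Translation by an element of norm $\lessapprox1$ changes $\bar{\mathrm H}$ by $o(1)$.

*Step 1: convexity.* Suppose $y$ and $a_{\pm s}y$ have height $\lessapprox1$. We claim
$$\bar{\mathrm H}(a_sy)+\bar{\mathrm H}(a_{-s}y)\ge2\bar{\mathrm H}(y)-Cs^2/\varepsilon-o(1).\tag{2}$$
We may assume $ms<\sigma/4$. Each cell occurring in (2) determines the $R^{-\sigma/2}$-cell of $y$ up to $O(1)$ choices. So we may condition on the latter cell, and write $y=\exp(w)y_0$ with $\|w\|\lesssim R^{-\sigma/2}$.

For an integer vector $\mathbf n=(n_\lambda)$, let $F(\mathbf n)$ be the joint entropy of the components $w_\lambda$, measured in dyadic cubes of side $\asymp R^{-\sigma-n_\lambda s}$. Since $a_{\pm s}y=\exp(\operatorname{Ad}(a_{\pm s})w)a_{\pm s}y_0$, we have
$$\mathrm H_{\sigma+js}(a_{\pm s}y)=F\big((j\pm\lambda)_\lambda\big)+o(1),\qquad\mathrm H_{\sigma+js}(y)=F(j,\dots,j)+o(1).$$

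By submodularity, replacing two vectors by their coordinatewise minimum and maximum does not increase the sum of their $F$-values. Use such replacements to sort the $2M$ vectors $(j\pm\lambda)_\lambda$, $1\le j\le M$, in all coordinates at once. For $m\le j\le M-m$, exactly $2j$ entries in each coordinate are at most $j$. So the sorted list agrees with the list of constant vectors $1,1,2,2,\dots,M,M$, except in $O(m)$ places, where the entries differ by at most $m$. Each exception changes $F$ by at most $Cs+o(1)$. Dividing by $M$ gives (2).

*Step 2: monotonicity.* Fix $L$, and let $S\subset V(R^L)$ be substantial with $Sx\subset Z$. Let $v$ be uniform in $S$, and put $z_t=a_{-t}vx$. We claim that for $0\le t\le L-s$,
$$\bar{\mathrm H}(z_{t+s})\le\bar{\mathrm H}(z_t)+Cs^2/\varepsilon+o(1).\tag{3}$$
Let $r_0$ be uniform in $[0,1]$ and independent of $v$. Write
$$y=u_{-r_0}z_{t+s}=a_{-t-s}v^*x,\qquad v^*\in V(CR^L).$$
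Given $r_0$, the element $v^*$ is uniform on a translate of $S$. Hence
$$\mathrm I(r_0;v^*)\le\log_R\big(|V(CR^L)|/|S|\big)=o(1).$$
Let $r_1,r_2$ be conditionally independent copies of $r_0$ given $v^*$. Then $\mathrm I(r_1,r_2;v^*)$ and $\mathrm I(r_1;r_2)$ are $o(1)$. The second bound implies that $|r_1-r_2|\gtrapprox1$ with probability $1-o(1)$. The first gives
$$\bar{\mathrm H}(y\mid r_1,r_2)\ge\bar{\mathrm H}(y)-o(1)\ge\bar{\mathrm H}(y\mid r_0)-o(1)=\bar{\mathrm H}(z_{t+s})-o(1).\tag{4}$$

When $|r_1-r_2|\gtrapprox1$, the Bruhat decomposition in $\mathrm{SL}_2$ gives $u_{r_2-r_1}=p_2\omega p_1$. Here $\omega$ is the Weyl element, and the $p_i$ are lower triangular of norm $\lessapprox1$. With $g=p_1u_{r_1}$,
$$a_su_{r_1}=(a_sp_1^{-1}a_{-s})\,a_sg,\qquad a_su_{r_2}=(a_sp_2a_{-s}\omega)\,a_{-s}g.$$
Both bracketed factors have norm $\lessapprox1$. Apply (2) to $gy$, conditionally on $(r_1,r_2)$. The remaining pairs $(r_1,r_2)$ contribute $o(1)$, since all entropies are bounded. Each $a_su_{r_i}y$ has the law of $z_t$, and conditioning decreases entropy. We obtain
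$$2\bar{\mathrm H}(z_t)\ge2\bar{\mathrm H}(y\mid r_1,r_2)-Cs^2/\varepsilon-o(1).$$
Together with (4), this proves (3).

*Step 3: return to sets.* Sum (3), with $M$ so large that $Ls\le\varepsilon^2$. For $0\le t\le L$ this gives
$$\mathrm H_\sigma(z_t)\le\alpha_\sigma(Z)+C\varepsilon.$$
By Markov's inequality, the cells of probability at least $R^{-\alpha_\sigma(Z)-(C+1)\varepsilon}$ carry mass $\gtrsim1$. As $\varepsilon$ is arbitrary, for each fixed $t\in[0,L]$ and $\varepsilon'>0$ there is a substantial $S'\subset S$ with $\alpha_\sigma(a_{-t}S'x)\le\alpha_\sigma(Z)+\varepsilon'$.

Take $L=3j$ and $\varepsilon'=1/j$. Apply this successively for all $t\in[0,2j]\cap j^{-1}\mathbb Z$, obtaining a single set $S'$. Then $Z^{(j)}=a_{-j}S'x\subset a_{-j}Z$ satisfies
$$\alpha_\sigma(a_tZ^{(j)})\le\alpha_\sigma(Z)+C/j\qquad(|t|\le j).$$
It contains $va_{-j}x$ for a substantial set of $v\in V(R^{2j})$. Diagonalize in $j$ and apply Lemma 3.2. ∎

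## 5. Generic sets have excess entropy

**Lemma 5.1.** *For each representation $W$ there is $\eta>0$ with the following property. Let $Z$ be generic, $T=R^b$ with $b>0$ fixed, and $S\subset[0,T]$ with $|S|\gtrapprox T^{1-\eta}$. Suppose that for $r\in S$ we have $u_rg\Gamma\in Z$ and $\|u_rg\gamma_r\|\lessapprox1$, where $\gamma_r\in\Gamma$. Then the span of the $\gamma_r$ in $\operatorname{End}W$ contains the image of $G$.*

*Proof.* Let $G$ act on $\operatorname{End}W$ by left multiplication. Put $D=\dim\operatorname{End}W$ and $T_j=T^{\theta^j}$, with $\theta>0$ small. Suppose the conclusion fails. We construct $S=S_0\supset\dots\supset S_D$ such that $S_j$ lies in an interval of length $T_j$, has measure $\gtrapprox T^{-\eta}T_j$, and the spaces $\mathcal A_j=\operatorname{span}\{\gamma_r:r\in S_j\}$ strictly decrease. This is absurd, since they are nonzero.

Suppose $S_j$ is given. The rational space $\mathcal A_j$ is not $G$-invariant, since otherwise it would contain $G\gamma_r=G$. So its primitive integral Plücker vector $w$ is not invariant. Cut the interval into subintervals of length $T_{j+1}$. Keep those that meet $S_j$ in measure at least $|S_j|T_{j+1}/(4T_j)$. They carry at least half of $S_j$. If one of them gives a smaller span, it defines $S_{j+1}$.

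Otherwise, each kept subinterval supplies a basis $\gamma_{r'}$ of $\mathcal A_j$. For $r$ in that subinterval, $\|u_rg\gamma_{r'}\|\lessapprox T_{j+1}^C$, and so $\|u_rgw\|\lessapprox T_{j+1}^C$. By (F1), for all $r\in S_j$,
$$\|u_rgw\|+T_j\|\mathsf e\,u_rgw\|\lessapprox T^{C\eta}T_j^{C\theta}.$$
Apply (1) in the quotient of $\bigwedge\operatorname{End}W$ by its invariant vectors. It shows that the left side is $\gtrapprox T_j^{2^{-D}}$. This is a contradiction if first $\theta$, and then $\eta$, is small enough. ∎

Call a subset of $X$ *$K$-coherent* if any two of its points satisfy $z'=bz$, with both $b$ and $a_Kba_{-K}$ within $R^{-1}$ of $1$.

**Proposition 5.2.** *There is $c_0>0$ with the following property. If $V\ne G^+$ is admissible, $Z$ is generic and $V$-thick, and $K>0$ is fixed, then $Z$ cannot be covered by $R^{(Q+c_0)K}$ sets that are $K$-coherent.*

*Proof.* Let $W=\bigwedge^{\dim G^+}\mathfrak g$, and let $\Lambda\in W^*$ be the determinant of the projection to $\mathfrak g/\mathfrak g^{\le0}$. Then $\Lambda(pw)=\chi(p)\Lambda(w)$ for a character $\chi$ of $P^-$. Define a norm on $W$ by
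$$N(w)=\sup_{v\in V(1)}|\Lambda(vw)|+R^{-K}\|w\|,$$
and let $\|\cdot\|_N$ be the associated operator norm. Since $U\subset V$, (F1) gives $\|u_r\|_N\lesssim(1+|r|)^C$.

We first find a bounded $g_*\in G$ with
$$\|g_*\|_N\gtrsim R^K.\tag{5}$$
Take a unit vector $\zeta\in\mathfrak v^\perp$ of some weight $\lambda$, and let $\mathfrak n$ be its orthogonal complement in $\mathfrak g^{>0}$. Let $w_0\in W$ be a unit vector representing $\mathbb R\mathsf h+\mathfrak n$. For $v\in V$, the image of this subspace under $\operatorname{Ad}v$ contains $\operatorname{Ad}(v)(\mathbb R\mathsf h+\mathfrak v)=\mathbb R\mathsf h+\mathfrak v$, hence $\mathsf h$. So $\Lambda(vw_0)=0$ and $N(w_0)=R^{-K}$. On the other hand, $[\zeta,\mathsf h]=-\lambda\zeta$, so the polynomial $x\mapsto\Lambda(\exp(x\zeta)w_0)$ has derivative of size $\asymp1$ at $0$. This proves (5).

Now suppose a covering exists. Put $T=R^{\theta K}$, with $\theta>0$ small. By thickness and Fubini, there is $g$ with $u_rg\Gamma\in Z$ for a substantial set of $r\in[0,T]$. Choose $\rho_0\to0$ with $\rho_0\gtrapprox1$, much smaller than the injectivity radius on $Z$. By pigeonholing, for $r$ in a substantial set $S$ we have
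$$u_rg\gamma_r=g_rh_0,$$
where $\gamma_r\in\Gamma$, $h_0\Gamma\in Z$, $\|h_0\|\lessapprox1$, and $g_r$ is within $\rho_0$ of $1$.

The sets $S_r=\{v\in V(\rho_0):vg_rh_0\Gamma\in Z\}$ are substantial in $V(1)$. By injectivity and Lemma 3.3(2), $\bigcup_r\pi(S_rg_r)$ is covered by $R^{(Q+c_0)K}$ balls of radius $R^{-K}$. Apply Lemma 3.4. It gives $r_0\in S$ and $S'\subset S$ with $|S'|\gtrapprox R^{-c_0K}T$, such that for each $r\in S'$ the following holds on a set of $v\in V(1)$ of measure $\gtrapprox R^{-c_0K}$:
$$vg_rg_{r_0}^{-1}=pnv',\qquad p\in P^-\text{ near }1,\quad|n|_+\lesssim R^{-K},\quad v'\in V(1).$$
For these $v$ we have $|\Lambda(vg_rg_{r_0}^{-1}w)|\lesssim N(w)$ for all $w$. By (F1), $\|g_rg_{r_0}^{-1}\|_N\lessapprox R^{Cc_0K}$.

Put $h_1=g_{r_0}h_0$. Then
$$h_1(\gamma_{r_0}^{-1}\gamma_r)h_1^{-1}=u_{r_0-r}\,g_rg_{r_0}^{-1}.\tag{6}$$
So the integral matrices $\gamma_{r_0}^{-1}\gamma_r$ have size $\lessapprox T^C$. If $c_0\le\eta\theta$, Lemma 5.1 shows that those with $r\in S'$ span a space containing $h_1^{-1}g_*h_1$. By Cramer's rule, $g_*$ is a combination of boundedly many operators (6), with coefficients $\lessapprox T^C$. Hence
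$$\|g_*\|_N\lessapprox R^{C(\theta+c_0)K}.$$
This contradicts (5) if first $\theta$, and then $c_0$, is small enough. ∎

## 6. A new direction

**Proposition 6.1.** *Let $V\ne G^+$ be admissible, and suppose a bad $V$-thick set exists. Then there are a bad $V$-thick set $Z$, a point $z_0\in X$, and a polynomial map $P:V\to\mathfrak v^\perp$ of bounded degree, such that:*

1. *the coefficients of $P$ are $\lessapprox1$, and its nonconstant part is not negligible;*
2. *$\exp(P(v))z_0$ is negligibly close to $V(C)Z$ for a substantial set of $v\in V(1)$.*

*Proof.* Fix a large $\sigma$ and put $\varepsilon=1/\sigma$. By diagonalization in $\sigma$, it suffices to obtain a nonconstant part of size $\gtrsim R^{-m}$, and distance $\lessapprox R^{-\sigma}$ on a set of measure $\gtrapprox R^{-4\varepsilon}$.

*Step 1: a set of minimal dimension.* Let $\alpha$ be the infimum of $\alpha_\sigma$ over all bad $V$-thick sets. There is a fixed $t_0$ with the following property.

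> $(*)$ If a bad set contains $vx$ for some $x$ and a substantial set of $v\in V(R^{t_0})$, then it has $\alpha_\sigma\ge\alpha-\varepsilon$.

Otherwise we could diagonalize counterexamples with $t_0\to\infty$ and apply Lemma 3.2. This would give a bad thick set with $\alpha_\sigma\le\alpha-\varepsilon$.

By Proposition 4.1, choose a bad $V$-thick set $Z_0$ with
$$\alpha_\sigma(a_tZ_0)\le\alpha+\varepsilon\quad\text{for all fixed }t.\tag{7}$$
Fix an integer $s\ge t_0+\sigma$, and put $\delta=R^{-2ms}$.

*Step 2: many points with a common future.* The *itinerary* of $z\in Z_0$ on $[j,J]$ is the list of the $\delta$-cells of $a_{is}z$ for $j\le i\le J$. Two points with the same itinerary satisfy $a_{js}z'=\exp(w)a_{js}z$, with
$$\|\operatorname{Ad}(a_t)w\|\lesssim\delta\qquad(0\le t\le(J-j)s).$$
This follows step by step, because $\delta R^{ms}$ is far below the injectivity radius.

By Proposition 5.2, there are more than $R^{(Q+c_0)Js}$ itineraries on $[0,J]$. There are at most $R^{Cs}$ on $[J-3m,J]$. Take $J$ large and fixed. Then for some $1\le j\le J-3m$, some itinerary on $[j,J]$ has at least $R^{(Q+c_0/2)s}$ extensions to $[j-1,J]$.

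Put $Z_1=a_{js}Z_0$. We have found that many points $y_i=g_iy\in Z_1$, with $g_i=\exp w_i$, such that the points $a_{-s}y_i$ lie in distinct $\delta$-cells and
$$\|\operatorname{Ad}(a_t)w_i\|\lesssim\delta\qquad(0\le t\le3ms).\tag{8}$$

For $\lambda>0$, the map $(\operatorname{ad}\mathsf e)^\lambda:\mathfrak g^{-\lambda}\to\mathfrak g^\lambda$ is an isomorphism. Let $\mathfrak v^-$ be the sum of the preimages of the spaces $\mathfrak v^\lambda$. The image under $\operatorname{Ad}a_{-s}$ of an $O(\delta)$-ball in $\mathfrak v^-+\mathfrak g^{\ge0}$ is covered by $O(R^{Qs})$ balls of radius $\delta$. So for each $i'$, only $O(R^{Qs})$ indices $i$ have $w_i-w_{i'}$ within $\delta R^{-ms}=\delta^{3/2}$ of $\mathfrak v^-+\mathfrak g^{\ge0}$. We may therefore keep $\gtrsim R^{c_0s/2}$ indices such that
$$\operatorname{dist}(w_i-w_{i'},\ \mathfrak v^-+\mathfrak g^{\ge0})\ge\delta^{3/2}\qquad(i\ne i').\tag{9}$$

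Define
$$\Delta(i,i')=\sup_{v\in V(1)}d_+\big(\pi(vg_ig_{i'}^{-1}),V\big).$$
The $\mathfrak v^\perp$-coordinate of $\pi(vg_ig_{i'}^{-1})$ equals $\operatorname{pr}_{\mathfrak v^\perp}\operatorname{Ad}(v)(w_i-w_{i'})+O(\delta^2)$. Take $v=u_r$. The coefficient of $r^\lambda$ in the weight $\lambda$ component of $\operatorname{Ad}(u_r)w$ is $(\operatorname{ad}\mathsf e)^\lambda w_{-\lambda}/\lambda!$. So (8) and (9) give
$$R^{-3ms}=\delta^{3/2}\lesssim\Delta(i,i')\lesssim\delta^{1/m}=R^{-2s}\qquad(i\ne i').\tag{10}$$

*Step 3: a pair that overlaps at its scale of divergence.* The sets $S_i=\{v\in V(1):vy_i\in Z_1\}$ are substantial. We claim that there are $i,i'$ and an integer $\tau\in[s,3ms]$ such that $\Delta(i,i')>R^{-\tau-1}$ and
$$S=\{v\in S_i:\ d_+(\pi(vg_ig_{i'}^{-1}),S_{i'})\le CR^{-\tau}\}\ \text{ is substantial.}\tag{11}$$

Suppose a substantial subfamily satisfies $\Delta(i,i_\tau)\le R^{-\tau}$ for some index $i_\tau$. By (10), this holds for the whole family when $\tau=s$. By Lemma 3.3(1), the sets $\pi(V(1)g_i)$ of the subfamily are together covered by $O(R^{Q\tau})$ balls of radius $R^{-\tau}$. Lemma 3.4 gives an index $i'$ and a substantial subfamily of indices $i$ satisfying (11).

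If one of these has $\Delta(i,i')>R^{-\tau-1}$, we are done. Otherwise we repeat with $\tau+1$ and $i_{\tau+1}=i'$. After a fixed number of steps the subfamily still has at least two elements. By (10), the process therefore stops by $\tau=3ms$.

*Step 4: the drift.* Put $g=g_ig_{i'}^{-1}$, $Z=a_\tau Z_1$ and $z(v)=a_\tau vy_i$. Then $z(v)\in Z$ for $v\in S$. Write
$$vg=p\exp(\xi(v))v'',\qquad p\in P^-,\quad\xi(v)\in\mathfrak v^\perp,\quad v''\in V.$$
Here $p$ is within $O(\delta)$ of $1$. Put $\hat\xi=\operatorname{Ad}(a_\tau)\xi$. For $v\in S$, (11) shows that $\|\hat\xi(v)\|\lesssim1$, and that $d_+(v'',v')\lesssim R^{-\tau}$ for some $v'\in S_{i'}$. Since $y_i=gy_{i'}$,
$$z(v)=(a_\tau pa_{-\tau})\exp(\hat\xi(v))\,(a_\tau v''v'^{-1}a_{-\tau})\,a_\tau v'y_{i'}.$$
So $\exp(-\hat\xi(v))z(v)$ is within $O(\delta)$ of $V(C)Z$.

The vector $\xi(v)$ is an analytic function of $\operatorname{Ad}(v)\log g$, with uniformly bounded derivatives. Expand it to order $2m$. As $R^{m\tau}\delta^{2m+1}\le\delta$, we get a polynomial $P$ of bounded degree with $P=-\hat\xi+O(\delta)$ on $V(1)$. Thus
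$$\operatorname{dist}\big(\exp(P(v))z(v),\,V(C)Z\big)\lesssim\delta\qquad(v\in S).\tag{12}$$
Since $P$ is bounded on $S$, its coefficients are $\lessapprox1$ by (F1). By (8), $\|P(1)\|\lesssim\delta$. Since $\Delta(i,i')>R^{-\tau-1}$, we have $\sup_{V(1)}\|P\|\gtrsim R^{-m}$. So the nonconstant part of $P$ has size $\gtrsim R^{-m}$.

*Step 5: freezing the base point.* Let $\rho=R^{t_0-\tau}\le R^{-\sigma}$. For at least half of the $v_1\in S$, the set $S\cap V(\rho)v_1$ is substantial in $V(\rho)v_1$. For such $v_1$, property $(*)$ applies to the bad set $z(S\cap V(\rho)v_1)\subset Z$. So this set meets at least $R^{\alpha-2\varepsilon}$ of the $R^{-\sigma}$-cells. By (7), $Z$ meets at most $R^{\alpha+2\varepsilon}$ such cells.

Hence a single cell is met for a set of $v_1$ of measure $\gtrapprox R^{-4\varepsilon}$. Let $z_0$ be a point of that cell. For each such $v_1$ there is $v\in S$ with
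$$\|P(v)-P(v_1)\|\lessapprox R^{-\sigma},\qquad\operatorname{dist}(z(v),z_0)\lesssim R^{-\sigma}.$$
By (12), $\exp(P(v_1))z_0$ is at distance $\lessapprox R^{-\sigma}$ from $V(C)Z$. ∎

## 7. Enlarging the group

**Proposition 7.1.** *If $V\ne G^+$ is admissible and a bad $V$-thick set exists, then there are an admissible $V'$ with $\dim V'=\dim V+1$ and a bad $V'$-thick set.*

*Proof.* Take $Z,z_0,P$ from Proposition 6.1. Write the variable of $P$ in exponential coordinates $\theta=(\theta_j)$, and put $q(\theta)=\exp P(\theta)$. By thickness, there is a bounded set $\mathcal S$ of pairs $(v,\theta)$, of measure $\gtrapprox1$, for which $vq(\theta)z_0$ is negligibly close to $Z$.

*The direction.* The polynomial map $v\exp\xi\mapsto\xi$ from $G^+$ to $\mathfrak v^\perp$ is left $V$-invariant and sends $q$ to $P$. Hence
$$\|\partial_jP\|\lessapprox\operatorname{dist}\big((\partial_jq)q^{-1},\mathfrak v\big).$$
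So for some $j$, with $w(\theta)=(\partial_jq)q^{-1}$, the polynomial
$$\Psi(v,\theta)=\operatorname{pr}_{\mathfrak v^\perp}\operatorname{Ad}(v)w(\theta)$$
is not negligible. Let $\lambda$ be the largest weight for which the component $\Psi_\lambda$ is not negligible.

For a unit vector $Y\in\mathfrak v^{\lambda'}$, the derivative of $\Psi_{\lambda+\lambda'}$ along $v\mapsto\exp(xY)v$ is $\operatorname{pr}_{\mathfrak v^\perp}[Y,\Psi_\lambda]$. Therefore
$$[Y,\Psi_\lambda]\text{ is negligibly close to }\mathfrak v\text{ for all unit }Y\in\mathfrak v.\tag{13}$$
By (F1), we may discard from $\mathcal S$ the points where $\|\Psi_\lambda\|<R^{-1}\sup\|\Psi_\lambda\|$. After dyadic pigeonholing, $\|\Psi_\lambda\|\asymp\varrho$ on $\mathcal S$, where $R^{-b}\le\varrho\lessapprox1$ for a fixed $b>0$.

*A curve in that direction.* Consider the flow on pairs $(v,\theta)$ in which $\theta_j$ moves at unit speed, the other coordinates of $\theta$ are constant, and
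$$\dot vv^{-1}=-\operatorname{pr}_{\mathfrak v}\operatorname{Ad}(v)w(\theta).$$
The equation for each weight component of $\log v$ involves only $\theta$ and components of lower weight. So the flow preserves volume, and its trajectories through $\mathcal S$ are polynomials of bounded degree with coefficients $\lessapprox1$.

By Fubini, some trajectory $(v(r),\theta(r))$ lies in $\mathcal S$ for all $r$ in a substantial set $E\subset[0,1]$. The curve $\gamma(r)=v(r)q(\theta(r))$ satisfies
$$\dot\gamma\gamma^{-1}=\Psi(v(r),\theta(r)),$$
and $\gamma(r)z_0$ is negligibly close to $Z$ for $r\in E$.

*Magnification.* Fix $K\ge1$, and then a much larger $t$. Choose an interval of length $R^{\lambda(K-t)}/\varrho$ in which $E$ is substantial, and a point $r_0\in E$ in it. Put
$$\zeta=\varrho^{-1}\Psi_\lambda(v(r_0),\theta(r_0)),\qquad z_1=a_t\gamma(r_0)z_0.$$
Then $\|\zeta\|\asymp1$. Consider the curve
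$$x\longmapsto a_t\,\gamma(r_0+xR^{-\lambda t}/\varrho)\,\gamma(r_0)^{-1}a_{-t},\qquad|x|\le R^{\lambda K}.$$
In its right logarithmic derivative, the components of weight above $\lambda$ are negligible, and those of weight below $\lambda$ are $\lessapprox R^{b-t}$. The component of weight $\lambda$ differs from $\zeta$ by $\lessapprox R^{\lambda(K-t)+2b}$. Since $G^+$ is nilpotent, the curve is at distance $\lessapprox R^{-t+CK+2b}$ from $\exp(x\zeta)$.

Now use the thickness of $a_tZ$. If $t$ is large enough, $v\exp(x\zeta)z_1$ is within $R^{-K-1}$ of $a_tZ$ for a substantial set of
$$(v,x)\in V(R^K)\times[-R^{\lambda K},R^{\lambda K}].$$

By (13), the graded space $\mathfrak v+\mathbb R\zeta$ is a subalgebra up to a negligible error. Apply the Łojasiewicz inequality on the compact variety of graded subspaces of $\mathfrak g^{>0}$ containing $\mathsf e$. It gives an admissible $V'$ whose Lie algebra $\mathfrak v'$ is negligibly close to $\mathfrak v+\mathbb R\zeta$.

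On our box, the map
$$(v,x)\longmapsto\exp\operatorname{pr}_{\mathfrak v'}\log(v\exp x\zeta)$$
differs negligibly from $v\exp(x\zeta)$ and takes values in $V'(CR^K)$. It is triangular with respect to weights, so it is injective with constant Jacobian $\asymp1$. Hence the $R^{-K}$-neighbourhood of the bad set $a_tZ$ contains $v'z_1$ for a substantial set of $v'\in V'(CR^K)$.

Diagonalize in $K$. The neighbourhood becomes a negligible neighbourhood of a bad set, and so is bad. Lemma 3.2 finishes the proof. ∎

**Proof of Theorem 3.1.** Suppose $\beta=\alpha_1(Z)<\dim G$. By Proposition 4.1 there is a bad $U$-thick set. Applying Proposition 7.1 repeatedly, we get a bad $G^+$-thick set $Z'$.

Take $z\in Z'$ and a large fixed $t$. The point $y=a_{-t}z$ has height $\lessapprox1$. Let $\Omega$ be the set of products $pn$, where $p\in P^-$ is within $R^{-1}$ of $1$ and $n\in G^+(1)$. By thickness, $a_tgy$ is within $CR^{-1}$ of $Z'$ for a substantial set of $g\in\Omega$.

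Let $f_1\ge0$ be a smooth function that is at least $1$ on this neighbourhood of $Z'$, with $\mu(f_1)\lessapprox R^{\beta-\dim G}$. Take a smooth probability density on $G$, with bounded support, that is $\gtrsim1/|\Omega|$ on $\Omega$. Let $f_2$ be its pushforward under $g\mapsto gy$. Both functions can be chosen with $C^l$-norm at most $R^C$, where $C$ is independent of $t$. By (F3),
$$1\lessapprox\int f_1(a_tx)f_2(x)\,d\mu\lessapprox R^{\beta-\dim G}+R^{C-ct}.$$
This is false for large $t$. ∎

## 8. Proof of Theorem A

**Proposition 8.1.** *Let $\mathsf e$ be a fixed nilpotent element with a nonzero component in every $\mathfrak g_i$. Suppose $s\mapsto u_{Ts}g$ is Diophantine and $\|f\|_{\rm Lip}$ is moderate. Then $\big|\frac1T\int_0^Tf(u_rg\Gamma)\,dr-\mu(f)\big|$ is negligible.*

*Proof.* We may assume $\|f\|_{\rm Lip}\le1$ and $\mu(f)=0$. Suppose the average is not negligible. Replace $R$ by $R^{j(\iota)}$, where $j(\iota)\to\infty$ so slowly that the curve stays Diophantine. The average now has size $\eta\gtrapprox1$. After smoothing at scale $c\eta$, we may also assume $\|f\|_{C^l}\lessapprox1$. By Minkowski's theorem $g\mathfrak g_{\mathbb Z}$ has a bounded nonzero vector, so $T$ is huge.

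Put $T_0=R^{1/(2m)}$ and $F(z)=\frac1{T_0}\int_0^{T_0}f(u_rz)\,dr$. The function $F$ has Lipschitz constant $\lesssim R^{1/2}$, and $\|F\|_2^2\lessapprox R^{-c}$ by (F3). Let $Z_0=\{|F|\ge\eta/2\}$. By Chebyshev's inequality, the $CR^{-1}$-neighbourhood of $Z_0$ has measure $\lessapprox R^{-c}$. Hence every generic subset of $Z_0$ has $\alpha_1\le\dim G-c$.

The averages of $F$ and $f$ along the orbit differ by $O(T_0/T)$. So $u_rg\Gamma\in Z_0$ for a substantial set of $r\in[0,T]$. Apply Lemma 2.2 to $s\mapsto a_tu_{Ts}g$, with $Y=R^b\mathsf e$ and $B=R^b$. Each instance of (1), with a loss $R^{-1/i}$, fails only on a proportion of $r$ that is at most a fixed negative power of $R$. By diagonalization, a substantial set of $r$ gives a generic subset of $Z_0$. By Lemma 3.2 it contains a $U$-thick set, contradicting Theorem 3.1. ∎

**Proposition 8.2.** *If $\phi$ is a Diophantine $\mathcal F$-map and $\|f\|_{\rm Lip},\|\psi\|_{\rm Lip}\lesssim1$, then the left side of Theorem A is negligible.*

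*Proof.* We induct on the number of factors $G_i$. The case of no factors is trivial.

*The velocity is nearly nilpotent.* Let $M=\max_j\sup\|(\partial_j\phi)\phi^{-1}\|$, attained at $j=1$, say. The map $\phi(s)\phi(0)^{-1}$ is bounded on a cube of side $1/(1+M)$, so it has norm $\lesssim(1+M)^C$ on $I$. By Minkowski's theorem and the Diophantine property, $M$ is huge.

Put $Y=M^{-1}(\partial_1\phi)\phi^{-1}$ and $\Phi=\operatorname{Ad}\phi$. Since $Y$ lies in a fixed finite-dimensional space, its derivatives are bounded. By induction on $i$,
$$(\partial_1^i\Phi)\Phi^{-1}=M^i(\operatorname{ad}Y)^i+O(M^{i-1}).$$
By linear dependence over the fraction field of the analytic functions, all $F\in\mathcal F$ satisfy one equation $\sum_{i\le N}c_i\partial_1^iF=0$, with fixed analytic $c_i$ and $c_N\not\equiv0$. Apply this to $\Phi$ and use (F1). We get $\sup\|(\operatorname{ad}Y)^N\|\lesssim1/M$.

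Write $G=G'\times G''$, where $G'$ is the product of the factors for which $\sup\|Y_i\|$ is not negligible. There is at least one such factor. Write $\phi=(\phi_1,\phi_2)$ accordingly. Let $p$ be the largest integer for which $\sup\|\bigwedge^p\operatorname{ad}Y\|$ is not negligible.

By the Łojasiewicz inequality, there are a negligible $\nu\ge1/M$ and nilpotent elements $\tilde Y(s)\in\mathfrak g'$ with
$$\|Y(s)-\tilde Y(s)\|\le\nu,\qquad\operatorname{rank}\operatorname{ad}\tilde Y(s)\le p.$$
Choose a huge $T$ with $T=\nu^{-o(1)}$. For $0\le r\le T$, let $s_r$ be $s$ with $r/M$ added to its first coordinate. We discard the negligible strip where $s_T\notin I$. The right logarithmic derivative of $r\mapsto\exp(-r\tilde Y(s))\phi(s_r)\phi(s)^{-1}$ is $O(T^C\nu)$. So $\phi(s_r)$ is negligibly close to $\exp(r\tilde Y(s))\phi(s)$. Up to a negligible error, we may therefore replace $f(\phi(s)\Gamma)$ in the integral by
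$$\frac1T\int_0^Tf\big(\exp(r\tilde Y(s))\phi(s)\Gamma\big)\,dr.\tag{14}$$

*Most of these segments equidistribute.* Fix $K$. By (F1), Lemma 2.2 and diagonalization, the following hold uniformly outside a set of $s$ of measure at most $R^{-K}$.

- Neither $\bigwedge^p\operatorname{ad}\tilde Y(s)$ nor any component of $\tilde Y(s)$ in a factor of $\mathfrak g'$ is negligible.
- For each representation $W$ of $G'$ without nonzero invariant vectors, $\|\phi_1(s)w\|+T\|\tilde Y(s)\phi_1(s)w\|$ is huge for all $w\in W_{\mathbb Z}\setminus0$.

There are finitely many nilpotent $G'$-orbits. Fix a representative of each. Those of dimension $p$ are open and closed in the set of nilpotents with $\operatorname{rank}\operatorname{ad}=p$. Consider the compact subset of this set where the norm is at most $2$ and $\|\bigwedge^p\operatorname{ad}\|\ge\eta$. On it, the least norm of an element conjugating to a representative is bounded. The best bound is semialgebraic in $\eta$, hence $O(\eta^{-C})$.

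Along any sequence of non-exceptional $s$, we thus have $\tilde Y(s)=\operatorname{Ad}(h)\mathsf e$, with $h\in G'$ moderate and $\mathsf e$ fixed. The element $\mathsf e$ is nonzero in every factor of $\mathfrak g'$, and the curve $x\mapsto u_{Tx}h^{-1}\phi_1(s)$ is Diophantine.

Let $\bar f$ be the average of $f$ over $G'/\Gamma'$. By Proposition 8.1 for $G'$, (14) differs negligibly from $\bar f(\phi_2(s)\Gamma'')$. Since $K$ is arbitrary, we may replace $(f,\phi)$ by $(\bar f,\phi_2)$. The map $\phi_2$ is Diophantine, so the induction hypothesis applies. ∎

Suppose Theorem A fails. Then for each $\iota$ there are $\phi,f,\psi$, with $\|f\|_{\rm Lip},\|\psi\|_{\rm Lip}\le1$, whose error exceeds $\iota\,\mathcal D(\phi)^{-1/\iota}$. Put $R=\mathcal D(\phi)^{1/\iota}$. The error is at most $2$, so $R\ge\iota/2\to\infty$. Now $\mathcal D(\phi)=R^\iota$ is huge, while the error exceeds $R^{-1}$. This contradicts Lemma 2.1 and Proposition 8.2. ∎

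## 9. The expanding cone

**Proof of Corollary C.** Let $\mathcal C$ be the cone of linear forms that are nonnegative on $\mathfrak a^+$. We use two facts from [Shi, Lemmas 2.1 and 2.5].

- A vector invariant under $AU_H$, or under $A$ and the opposite group $U_H^-$, is $H$-invariant.
- The weight of a $U_H$-invariant weight vector lies in $\mathcal C$.

Call a weight $(\mu_1,\dots,\mu_q)$ of $A^q$ *good* if it is nonzero and all the tails $\nu_j=\mu_j+\dots+\mu_q$ lie in $\mathcal C$. Let $\Delta_j$ be the diagonal embedding of $H$ in the factors $j,\dots,q$. Let $W$ be a representation of $H^q$ without nonzero invariant vectors, and $w\in W\setminus0$. We claim that some vector in the span of $\Delta_1(U_H)w$ has a nonzero component of good weight.

This span contains a nonzero $\Delta_1(U_H)$-invariant vector. Let $w_1$ be one of its nonzero $\Delta_1(A)$-weight components. Order the weights of $A$ by a generic element that is positive on the roots of $U_H$. Inductively, let $w_{j+1}$ be the component of $w_j$ of lowest weight in the $j$-th factor. Comparing components shows that $w_j$ is $\Delta_j(U_H)$-invariant for each $j$. So all the tails of the weight of $w_q$ lie in $\mathcal C$.

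Suppose this weight is zero. Then each $w_j$ is $\Delta_j(H)$-invariant. Comparing lowest components, $w_{j+1}$ is invariant under $AU_H^-$ in the $j$-th factor, hence under that whole factor. So $w_q$ is $H^q$-invariant, a contradiction. This proves the claim.

Let $\mathbf b=(a_j\cdots a_1)_{j\le q}$. A good weight takes the value $\sum_j\nu_j(\log a_j)\ge c\min_j\langle a_j\rangle$ on $\log\mathbf b$. Let $u$ range over a fixed box containing the support of $\psi$. By the claim, the supremum of the good components of $\Delta_1(u)w$ is a norm on $W$. Hence
$$\sup_u\|\mathbf b\Delta_1(u)w\|\gtrsim e^{c\min_j\langle a_j\rangle}\|w\|.$$

Now apply Theorem A on $X^q$ to $\phi(u)=\mathbf b\Delta_1(u)\mathbf g$, where $\mathbf g$ is a bounded lift of $(x_j)$. In exponential coordinates, $\operatorname{Ad}\phi$ is polynomial of bounded degree. Write $w_{\mathbf L}=w'+w''$, with $w'$ invariant under $H^q$ and $w''$ in the invariant complement. This decomposition is $G^q$-equivariant and defined over a number field.

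The Galois conjugates of $\operatorname{Lie}H$ span $\mathfrak g$, so $w''\ne0$ when $\mathbf L$ is not normal. By Liouville's inequality, $\|w''\|\gtrsim\|w_{\mathbf L}\|^{-C}$. Therefore
$$\sup\|\phi w_{\mathbf L}\|\gtrsim\max\big(\|w_{\mathbf L}\|,\ e^{c\min_j\langle a_j\rangle}\|w_{\mathbf L}\|^{-C}\big)\ge e^{c'\min_j\langle a_j\rangle}.$$
Theorem A gives the result. ∎

**Proof of Corollary D.** By Theorem A, it suffices to prove that in each representation without nonzero invariant vectors,
$$\sup_s\|a_{\mathbf t}u(\varphi(s))w\|\gtrsim e^{c\min_it_i}\|w\|.\tag{15}$$
Restricting to a suitable polynomial curve in $I$, we may assume $k=1$. Permuting coordinates, we may assume $t_1\ge\dots\ge t_n$.

Index matrices by $0,\dots,n$. Let $\mathcal W(s)$ be the Wronskian matrix of $(1,\varphi)$. On some compact interval its leading principal minors do not vanish. There we can write $\mathcal W=L\gamma$, with $L$ lower triangular and $\gamma$ upper unipotent with first row $(1,\varphi)$. Since $\mathcal W'\mathcal W^{-1}$ is a companion matrix,
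$$\gamma'\gamma^{-1}=\sum_{i=1}^nc_i(s)E_{i-1,i},\qquad c_i(s)\ne0.$$
By the ordering of the $t_i$, the matrix $a_{\mathbf t}\gamma\,u(\varphi)^{-1}a_{\mathbf t}^{-1}$ is bounded. So we may replace $u(\varphi)$ by $\gamma$ in (15).

Let $h_j=\operatorname{diag}(j,j-2,\dots,-j,0,\dots,0)$ for $1\le j\le n$. Then $\log a_{\mathbf t}=\sum\tau_jh_j$, where
$$\tau_n=t_n/n,\qquad(j-1)\tau_{j-1}=2\sum_{i\ge j}\tau_i+t_{j-1}-t_j.$$
In particular, every $\tau_j\gtrsim t_n$. As in the previous proof, it suffices to show that for $w\ne0$, some $\gamma(s)w$ has a nonzero component of a weight $\chi\ne0$ with $\chi(h_j)\ge0$ for all $j$.

Take the component of $\gamma(s)w$ of highest $h_n$-weight that is not identically zero. Fix an $s$ where its value $w_n$ is nonzero. Put $e_j=\sum_{i\le j}c_i(s)E_{i-1,i}$. The differential equation gives $e_nw_n=0$.

Inductively, let $w_{j-1}$ be the component of $w_j$ of highest $h_{j-1}$-weight. The highest $h_{j-1}$-component of $e_j$ is $e_{j-1}$, so $e_{j-1}w_{j-1}=0$. Each pair $e_j,h_j$ belongs to an $\mathfrak{sl}_2$-triple with third element $f_j=\sum_{i\le j}b_{ij}E_{i,i-1}$, where all $b_{ij}\ne0$. So the weight $\chi$ of $w_1$ satisfies $\chi(h_j)\ge0$ for all $j$.

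Suppose $\chi=0$. Then $f_jw_j=0$ for all $j$. For $j\ge2$, the highest $h_{j-1}$-component of this equation is $E_{j,j-1}w_{j-1}=0$. Hence $w_1$ has weight zero and is killed by every $E_{j,j-1}$. It is therefore invariant, a contradiction. ∎
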